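\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{a4wide}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\p}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cs}{{\rm C}$^\ast$}
\newcommand{\n}[1]{\|#1\|}
\newcommand{\nn}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
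\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Compact perturbations of representations]{Compact perturbations of representations\\ of von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study lifting problems for homomorphisms from von Neumann algebras into the Calkin algebra, and into the quotient of a II$_\infty$ factor by its Breuer ideal. We show that a homomorphism defined on a properly infinite algebra comes, up to an inner automorphism of the quotient, from a normal representation, provided that it is Borel measurable or that the Open Coloring Axiom (OCA) holds. For the Calkin algebra the same is true of II$_1$ factors with property $\Gamma$. Thus, under OCA, the unital extensions of a type III factor by the compact operators are classified by a single Fredholm index, while under the Continuum Hypothesis they are not. It also follows from OCA that two II$_\infty$ factors are isomorphic if and only if their Calkin algebras are, which extends Farah's rigidity theorem to type II.
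\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent
In this paper $\Hh$ is a separable Hilbert space of infinite dimension, $\BB(\Hh)$ is the algebra of bounded operators on it, $\KK(\Hh)$ is the ideal of compact operators, and $\pi$ is the quotient map onto the Calkin algebra $\QQ(\Hh)$. More generally, if $N$ is a factor of type I$_\infty$ or II$_\infty$, then $\KK(N)$ is the norm closed ideal generated by the finite projections \cite{breuer}, and $\pi$ is the quotient map onto $\QQ(N)=N/\KK(N)$. All von Neumann algebras are assumed to have separable preduals. We write $M_1$ for the closed unit ball of $M$, and `homomorphism' means a $^\ast$-homomorphism, not necessarily unital.

For a separable commutative subalgebra of $\QQ(\Hh)$, the theory of Brown, Douglas and Fillmore \cite{BDF} identifies the obstruction to lifting. Without separability the picture is very different. Uncountable commuting families need not have commuting lifts (see \cite{vaccaro1}), and every \cs-algebra of density $\aleph_1$ embeds into $\QQ(\Hh)$ \cite{FHV}. A natural nonseparable problem was raised by Kochanek \cite{K}, who asked when a family satisfying the semigroup law modulo $\KK(\Hh)$ is a compact perturbation of a strongly continuous semigroup. He applied the BDF theory to the separable algebra generated at dyadic times, and obtained continuity of the lift by passing to the von Neumann algebra that it generates.

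We pose the lifting problem for a whole von Neumann algebra $M$ at once. Suppose that operators $Q(x)$, $x\in M$, satisfy
\begin{equation}\label{modK}
Q(x+\lambda y)-Q(x)-\lambda Q(y)\in\KK(\Hh),\qquad Q(x^\ast y)-Q(x)^\ast Q(y)\in\KK(\Hh)
\end{equation}
for all $x,y\in M$ and $\lambda\in\C$, so that $\p=\pi Q$ is a homomorphism. Is $Q$ a compact perturbation of a normal representation? Because of the Fredholm index, one has to allow conjugation by a unitary of the quotient. Accordingly, we call a homomorphism $\p\colon M\to\QQ(N)$ {\it trivial} if
\begin{equation}\label{trivial}
\p(x)=v\,\pi(\sigma(x))\,v^\ast\qquad (x\in M)
\end{equation}
for a normal homomorphism $\sigma\colon M\to N$ and a unitary $v\in\QQ(N)$. We call $\p$ {\it Borel} if $\p=\pi f$ on $M_1$ for some map $f\colon M_1\to N_1$ which is Borel for the weak operator topologies. Every trivial homomorphism is Borel.

Two well-known theorems are special cases of this problem. If $Q$ is the compression of a normal representation to an essentially reducing subspace, then $\p$ is trivial by the theorem of Johnson--Parrott \cite{JP} and Popa \cite{popa}. If $M=\BB(\Hh)$ and $\p$ vanishes on $\KK(\Hh)$, we are dealing with an endomorphism of $\QQ(\Hh)$. Here the Continuum Hypothesis (CH) gives outer automorphisms \cite{PW}. On the other hand, Todor\v{c}evi\'c's Open Coloring Axiom (OCA) implies that all automorphisms are inner, by Farah's theorem \cite{farah}, and that all endomorphisms are trivial, by Vaccaro's theorem \cite{vaccaro2}. For related results on coronas of separable algebras, see \cite{MV} and the survey \cite{FGVV}. We know of no earlier result of this kind for factors $M$ of type II or III, or for $N$ of type II$_\infty$, where the ideal is not norm separable.

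\vspace*{2mm}\noindent
{\bf Summary of the main results. }Let $\p\colon M\to\QQ(N)$ be a homomorphism. Assume either that $\p$ is Borel, or that OCA holds. Then:
\begin{enumerate}[label={\rm (\roman*)}, leftmargin=26pt]
\setlength{\itemsep}{3pt}
\item If $M$ is properly infinite, then $\p$ is trivial.
\item If $M$ is a II$_1$ factor with property $\Gamma$ (for instance, the hyperfinite one) and $N=\BB(\Hh)$, then $\p$ is trivial.
\item If $M=L^\infty[0,1]$ and $N=\BB(\Hh)$, then $\p$ is trivial outside a set of arbitrarily small measure.
\end{enumerate}
These assertions form Theorem~\ref{main_T}. The Borel case needs no additional axioms. Some hypothesis is necessary, since under CH every infinite-dimensional factor has a nontrivial embedding into $\QQ(\Hh)$ (Proposition~\ref{CH_P}).

\vspace*{2mm}\noindent
{\bf Corollaries from the main results. }Assume OCA.
\begin{itemize}[leftmargin=26pt]
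\setlength{\itemsep}{3pt}
\item The unital extensions of a type III factor by $\KK(\Hh)$ are classified by one integer. Those of the hyperfinite II$_1$ factor, or of a II$_\infty$ factor, are classified by an integer and a dimension in $(0,\infty]$.
\item If $N$ and $\widetilde N$ are factors of type I$_\infty$ or II$_\infty$, then $\QQ(N)\cong\QQ(\widetilde N)$ if and only if $N\cong\widetilde N$. Moreover, $\mathrm{Out}(\QQ(N))\cong\mathrm{Out}(N)$.
\item If a unital \cs-subalgebra of $\QQ(\Hh)$ is isomorphic to an algebra from (i) or (ii), then after one unitary conjugation all its weak$^\ast$ continuous semigroups lift to $C_0$-semigroups, and all its abelian subalgebras have abelian lifts.
\end{itemize}
See Corollaries \ref{BDF_C}--\ref{semigroup_C}. In particular, (i) contains the theorems of Farah and Vaccaro, neither of which is used in the proof. For homomorphisms from factors into $\QQ(\Hh)$, the only case which we leave open is that of II$_1$ factors without property $\Gamma$.

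Our approach is based on a property which we call {\it tameness}. It concerns only countable subsets of orthogonal corners of $M$, and in Section~3 we derive it from each of the two hypotheses. The coloring used there, and the passage from countably many Borel maps to one, adapt arguments of Veli\v{c}kovi\'c \cite{V} and Farah \cite{farah} to products of infinite sets. The idea of placing countable algebras in orthogonal corners comes from the work of Dow and Hart \cite{DH} on the measure algebra. The lifting arguments in Sections 4 and 5 take place in ZFC. Their main point is that a lift which almost commutes with an infinite system of matrix units is almost unique, and so it is forced to be almost multiplicative.

\section{Preliminaries and tools}
\subsection{A separable norm on the ideal}
From now on $N$ is a factor of type I$_\infty$ or II$_\infty$ acting on a separable Hilbert space, $\Tr$ is its trace (the usual one in type I), and $\n{T}_2=\Tr(T^\ast T)^{1/2}$. All infinite projections of $N$ are equivalent. By the spectral theorem and polar decomposition, contractions, projections and partial isometries of $\QQ(N)$ lift to elements of the same kind. We use the norm
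$$
\nn{T}=\sup\big\{|\Tr(TS)|\colon S\in N_1,\ \Tr|S|\leq 1\big\}\qquad (T\in N),
$$
which for $N=\BB(\Hh)$ is just the operator norm.

\begin{lemma}\label{norm_L}
\begin{enumerate}[label={\rm (\alph*)}, leftmargin=24pt]
\item We have $\n{\pi T}\leq\nn{T}\leq\min\{\n{T},\n{T}_2\}$ and $\nn{STS'}\leq\n{S}\,\nn{T}\,\n{S'}$. Also, $\nn{T^\ast}=\nn{T}$ and $\nn{T}^2\leq\nn{T^\ast T}$, and the norm is monotone on positive elements.
\item The norm $\nn{\cdot}$ is weakly lower semicontinuous on bounded sets, and $N_1$ is complete in it.
\item $\KK(N)$ is $\nn{\cdot}$-separable. If $K\in\KK(N)$ and $S_n\to 0$ strongly, then $\nn{S_nK}\to 0$.
\item The function $T\mapsto\n{\pi T}$ is Borel.
\end{enumerate}
\end{lemma}
\begin{proof}
If $0\leq c<\n{\pi T}$, then the spectral projection of $|T|$ for $(c,\infty)$ is infinite, so it has a subprojection of trace one. This gives $\nn{T}\geq c$. The rest of (a) follows from the trace property and the Cauchy--Schwarz inequality. Our norm is a supremum of moduli of normal functionals, hence lower semicontinuous. Therefore a Cauchy sequence in $N_1$ converges to each of its weak cluster points. Elements with $\n{K}_2<\infty$ are norm dense in $\KK(N)$ and $L^2(N,\Tr)$ is separable, which gives (c). Finally, $\n{\pi T}$ is the infimum of $\nn{T-K}$ over a countable $\nn{\cdot}$-dense subset of $\KK(N)$.
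\end{proof}

In most proofs a small $\e>0$ is fixed. We write $o(1)$ for a quantity which depends {\it only} on $\e$ and tends to zero with it, and $S\approx T$ means that $\nn{S-T}\leq o(1)$.

\subsection{Lifting problems}
The unitary in \eqref{trivial} is needed only in the unital case.

\begin{lemma}\label{trivial_L}
Let $\p=v\,\pi\sigma(\cdot)\,v^\ast$, where $\sigma\colon M\to N$ is a normal homomorphism and $v^\ast v\geq\pi\sigma(1)$ is a projection. Then $\p$ is trivial. If $\p(1)\neq 1$, we can take $v=1$ in \eqref{trivial}, and if $\p(1)=1$, we can take $\sigma$ unital.
\end{lemma}
\begin{proof}
We may assume that $v^\ast v=\pi\sigma(1)$. If $\p(1)\neq 1$, lift $v$ to a partial isometry $V$ with $V^\ast V\leq\sigma(1)$. The projection $\sigma(1)-V^\ast V$ is finite and $1-VV^\ast$ is infinite, so we can arrange that $V^\ast V=\sigma(1)$. Then $V\sigma(\cdot)V^\ast$ lifts $\p$. If $\p(1)=1$, choose an isometry $S$ with $SS^\ast=\sigma(1)$, and use $S^\ast\sigma(\cdot)S$ and the unitary $v\pi(S)$.
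\end{proof}

It follows that triviality is preserved under conjugation by an isometry of $\QQ(N)$, in both directions. Also, a homomorphism on a finite direct sum is trivial if it is trivial on each summand: move the corresponding maps $\sigma$ into orthogonal corners of $N$ and apply the lemma.

\begin{theorem}[\cite{FF}]\label{FF_T}
Every representation of a properly infinite von Neumann algebra with separable predual on a separable Hilbert space is normal.
\end{theorem}

\begin{theorem}[\cite{JP}, \cite{popa}, \cite{KW}]\label{JP_T}
Let $M\subseteq N$ be a unital von Neumann subalgebra. If $N=\BB(\Hh)$, or if $M$ is properly infinite, then the commutant of $\pi(M)$ in $\QQ(N)$ equals $\pi(M'\cap N)$.
\end{theorem}

Recall that OCA is the following statement: if a graph on a separable metric space has an open set of edges, then either it has an uncountable complete subgraph, or the space is a countable union of sets containing no edge. It is relatively consistent with ZFC \cite{T}. We use the Kuratowski--Ulam theorem and other standard facts on Baire category, for which see \cite{kechris}.

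\section{Tame homomorphisms}
\subsection{Generic lifts}
By a {\it block system} in $M$ we mean a sequence of pairwise orthogonal projections $p_k$, together with countable sets $F_k\subset p_kMp_k$ of partial isometries such that $0,p_k\in F_k$ and $a^\ast b\in F_k$ for all $a,b\in F_k$. For a set $X$ of indices let $\F_X=\prod_{k\in X}F_k$, with the product of the discrete topologies. We identify $\ba=(a_k)\in\F_X$ with the strong sum $\sum_k a_k\in M_1$.

\begin{definition}\label{tame_D}
A homomorphism $\p\colon M\to\QQ(N)$ is {\it tame} if for every block system and every $\e>0$ there are an infinite set $X$ and maps $L_k\colon F_k\to N_1$ ($k\in X$) such that:
\begin{enumerate}[label={\rm (T\arabic*)}, leftmargin=34pt]
\setlength{\itemsep}{3pt}
\item $\pi L_k(a)=\p(a)$ for $a\in F_k$;
\item $\nn{L_k(a)^\ast L_k(b)-L_k(a^\ast b)}\leq\e$ for $a,b\in F_k$, and $\nn{L_k(a)+L_k(b)-L_k(a+b)}\leq\e$ if also $a+b\in F_k$;
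\item if $z\in M_1$, $T\in N_1$ and $\pi T=\p(z)$, then for all but finitely many $k\in X$ and for every $a\in F_k$,
$$
za=az\ \Longrightarrow\ \nn{[T,L_k(a)]}\leq\e,\qquad za=0\ \Longrightarrow\ \nn{TL_k(a)}\leq\e.
$$
\end{enumerate}
\end{definition}

For the rest of this section we fix $\p$ and a block system. A {\it generic $\e$-lift} on an infinite set $X$ is a Borel map $f\colon\F_X\to N_1$ such that $\n{\pi f(\ba)-\p(\ba)}\leq\e$ for comeager many $\ba$ in some nonempty open set.

\begin{proposition}\label{generic_P}
If there is a generic $\e$-lift on $X$, then on a cofinite subset of $X$ there are maps $L_k$ satisfying {\rm (T1)--(T3)} with $o(1)$ in place of $\e$.
\end{proposition}
\begin{proof}
Let $f$ be such a lift. For $\bg\in\F_X$ and $a\in F_k$, let $\bg[k,a]$ be obtained by replacing $g_k$ with $a$, and put
$$
\partial_k^af(\bg)=f(\bg[k,a])-f(\bg[k,0]).
$$

\noindent
\underline{\it Part 1.} We begin with three remarks on category. First, a product of surjections between discrete sets is continuous and open, so preimages of comeager sets under it are comeager.

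Second, suppose that some assertion holds at comeager many points of the cylinder determined by a finite sequence $\ba^0$. We can discard the corresponding indices and replace $f$ by $\ba\mapsto f(\ba^0+\ba)-T^0$, where $T^0\in N_1$ lifts $\p(\ba^0)$. This changes neither the errors $\pi f-\p$ nor the differences $\partial_k^af$. We call it {\it freezing}. We shall do it twice, so that $\n{f}\leq 3$ throughout. After the first freezing, $\n{\pi f(\ba)-\p(\ba)}\leq\e$ on a comeager subset of $\F_X$.

Third, let $\Theta$ be a Borel map from a product $\prod_{k\in X}A_k$ of countable discrete sets into $N$, with $\n{\pi\Theta}\leq\eta$ on a comeager set, where $\eta>0$. By Lemma~\ref{norm_L}(c), for some $K\in\KK(N)$ the Borel set $\{\nn{\Theta-K}\leq 2\eta\}$ is nonmeager. Hence it is comeager in a cylinder $O$ determined by the coordinates $k<n$. Replacing one coordinate by a given value is a local homeomorphism, and there are countably many such operations. Therefore:
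\begin{itemize}[leftmargin=24pt]
\item[($\star$)] for comeager many points of $O$, the map $\Theta$ is within $2\eta$ of $K$ at all points obtained by changing one coordinate $k\geq n$.
\end{itemize}
In each application below, $\eta$ is an absolute constant times $\e$.

\vspace*{2mm}\noindent
\underline{\it Part 2.} For $\bg,\bh\in\F_X$ and $S\subseteq X$, let $\bg_S\bh$ agree with $\bg$ on $S$ and with $\bh$ off $S$. Apply ($\star$) with $A_k=F_k\times F_k\times\{0,1\}$ to
$$
\Theta(\bg,\bh,S)=f(\bg)+f(\bh)-f(\bg_S\bh)-f(\bh_S\bg).
$$
The last two terms are the same at $(\bg[k,a],\bh[k,0],S\cup\{k\})$ and at $(\bg[k,0],\bh[k,a],S\setminus\{k\})$. Hence $\partial_k^af(\bg)\approx\partial_k^af(\bh)$ for all $k\geq n$, $a\in F_k$ and comeager many $(\bg,\bh,S)\in O$. Fix a suitable pair $(\bh,S)$ by the Kuratowski--Ulam theorem and define $L_k(a)=\partial_k^af(\bh)$. After freezing again, we have
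\begin{equation}\label{difference}
\partial_k^af(\bg)\approx L_k(a)\quad\mbox{for all $k\in X$, $a\in F_k$ and comeager many $\bg\in\F_X$.}
\end{equation}
In particular, $\n{\pi L_k(a)-\p(a)}\leq o(1)$.

\vspace*{2mm}\noindent
\underline{\it Part 3.} Apply ($\star$) to $\Theta(\bg,\bh)=f(\bg)^\ast f(\bh)-f(\bg^\ast\bh)$. Choose a point as in ($\star$) such that $\bg$, $\bh$ and $\bg^\ast\bh$ satisfy \eqref{difference}. Give its $k$th coordinate the values $(a,b)$, $(a,0)$, $(0,b)$, $(0,0)$, and add the four values of $\Theta$ with the signs $+,-,-,+$. For large $k$ we obtain
$$
\partial_k^af(\bg)^\ast\,\partial_k^bf(\bh)\approx\partial_k^{a^\ast b}f(\bg^\ast\bh),
$$
that is, $L_k(a)^\ast L_k(b)\approx L_k(a^\ast b)$. For additivity use $A_k=\{(a,b)\in F_k^2\colon a+b\in F_k\}$ and $\Theta=f(\bg)+f(\bh)-f(\bg+\bh)$, and compare the values $(a,b)$ and $(0,0)$. Discarding finitely many indices, we get (T2).

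Given $z$ and $T$ as in (T3), let $\lambda(a)=za-az$ and $\Lambda(S)=TS-ST$, or else $\lambda(a)=za$ and $\Lambda(S)=TS$. Apply ($\star$) with $A_k=\{(a,b)\in F_k^2\colon\lambda(a)=\lambda(b)\}$ to $\Theta=\Lambda(f(\bg)-f(\bh))$. This is legitimate because $\lambda$ is weakly continuous, so that $\lambda(\bg)=\lambda(\bh)$ on this product. If $\lambda(a)=0$ and $k$ is large, comparison of $(a,0)$ with $(0,0)$ gives $\Lambda(L_k(a))\approx 0$.

Finally, a perturbation of norm $o(1)$ makes $S=L_k(a)$ an exact lift of $\p(a)$. As $a^\ast a$ is a projection, (T2) gives $|S|^4\approx|S|^2$. Since $(s-1)_+\leq|s^4-s^2|$ for $s\geq 0$, the contraction $S\max(1,|S|)^{-1}$ is $\approx S$, and it still lifts $\p(a)$. We take it as the final value of $L_k(a)$.
\end{proof}

\subsection{A coloring and a diagonal argument}
We now produce generic lifts without any measurability assumption on $\p$.

\begin{lemma}[{\bf `Coloring lemma'}]\label{coloring_L}
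Assume OCA and let $\e>0$. There are an infinite set $X$, a comeager set $G\subseteq\F_X$ and Borel maps $f_n\colon\F_X\to N_1$ such that every $\ba\in G$ satisfies $\n{\pi f_n(\ba)-\p(\ba)}\leq\e$ for some $n$.
\end{lemma}
\begin{proof}
Index the block system by the nodes of the binary tree. Let $Z$ be the set of pairs $(X,\ba)$, where $X$ is an infinite subset of a branch and $\ba\in\F_X$. For each such $X$ choose a projection $P_X$ lifting $\p(\sum_{k\in X}p_k)$. For each $(X,\ba)\in Z$ choose a contraction $T_{X,\ba}\in P_XNP_X$ lifting $\p(\ba)$. We give $Z$ the separable metrizable topology of pointwise convergence of $X$ and of $\ba$ (extended by zeros), together with strong convergence of $P_X$ and $T_{X,\ba}$.

Write $P,T$ and $P',T'$ for the operators attached to $(X,\ba)$ and $(X',\ba')$. We join these points by an edge if:
\begin{itemize}[leftmargin=24pt]
\item $X$ and $X'$ lie on different branches;
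\item $\ba$ and $\ba'$ agree on the finite set $X\cap X'$;
\item $\nn{TP'-PT'}>\e$ or $\nn{T'P-P'T}>\e$.
\end{itemize}
The branch depends continuously on $X$, so the first two conditions define an open set. The third is open by Lemma~\ref{norm_L}(b).

\vspace*{2mm}\noindent
{\it Claim. }There is no uncountable complete subgraph.

\vspace*{2mm}
Otherwise, the sequences $\ba$ occurring in it have a common extension $\mathbf{c}\in\prod_kF_k$. Let $C$ lift $\p(\mathbf{c})$. For every vertex of the subgraph, $K=PC-T$ and $H=CP-T$ belong to $\KK(N)$. By separability, some vertex is a limit of other vertices along which also $K'\to K$ and $H'\to H$ in $\nn{\cdot}$. We have
$$
TP'-PT'=PH'-KP',\qquad T'P-P'T=P'H-K'P.
$$
By Lemma~\ref{norm_L}(c), both expressions converge in $\nn{\cdot}$ to $PH-KP=0$. This contradicts the third condition.

\vspace*{2mm}
By OCA, $Z$ is a disjoint union of sets $Z_n$ containing no edge. Enumerate each $F_k$, and let $F_k^m$ consist of its first $m$ elements. Fix a metric for the compact weak topology of $N_1$, and finite partitions $\mathcal{U}_m$ of $N_1$ into sets of diameter less than $1/m$. Let $X^m$ be the set of nodes of $X$ of length at most $m$. If $(X,\ba)\in Z_n$, $n\leq m$, and $a_k\in F_k^m$ for all $k\in X^m$, then the {\it $m$-type} of $(X,\ba)$ is
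$$
\big(n,\ X^m,\ \ba|_{X^m},\ \mbox{the member of $\mathcal{U}_m$ containing $P_X$}\big).
$$
There are finitely many $m$-types. Choose one representative of each type that occurs, and then a branch $t$ different from the branches of all these countably many representatives. Choose $m_1<m_2<\ldots$ so that the node $t|m_{j+1}$ lies on the branch of no representative of an $m_j$-type. Let $X=\{t|m_j\colon j\geq 1\}$, and let $G$ be the dense $G_\delta$ set of those $\ba\in\F_X$ for which there are infinitely many $j$ with $a_k\in F_k^{m_j}$ for all $k\in X^{m_j}$.

Given $n$ and $\ba\in\F_X$, consider those $j$ for which the quadruple displayed above, with $m=m_j$, is an $m_j$-type that occurs. Let $P_j,T_j$ be the operators attached to its representative. They depend on finitely many coordinates of $\ba$. If there are infinitely many such $j$, let $f_n(\ba)$ be a weak cluster point of $(P_XT_j)$; otherwise put $f_n(\ba)=0$. A cluster point of a sequence in a compact metric space can be chosen in a Borel way, so we may take $f_n$ Borel.

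Now let $\ba\in G$ and $(X,\ba)\in Z_n$. Then there are infinitely many such $j$. The $j$th representative belongs to $Z_n$ and lies on another branch. Its index set meets $X$ exactly in $X^{m_j}$, where it agrees with $\ba$. As it is not joined to $(X,\ba)$, we get $\nn{T_{X,\ba}P_j-P_XT_j}\leq\e$. Since $P_j\to P_X$ weakly, it follows that $\nn{T_{X,\ba}-f_n(\ba)}\leq\e$.
\end{proof}

\begin{lemma}\label{diagonal_L}
If $X$, $G$ and $f_n$ are as in Lemma~\ref{coloring_L}, then there is a generic $3\e$-lift on some infinite subset of $X$.
\end{lemma}
\begin{proof}
Split $X$ into infinite sets $X_0,X_1,\ldots$, and put $Y_n=\F_{X_n}$, $Y_{\geq n}=\prod_{i\geq n}Y_i$. Let $g_n=R_nf_n$, where $R_n$ is a projection lifting $\p(\sum_{k\in X_n}p_k)$. The sets
$$
W_n=\big\{\mathbf{y}\in Y_{\geq 0}\colon\n{\pi g_n(\mathbf{y})-\p(y_n)}\leq\e\big\}
$$
cover $G$. Their sections at fixed $y_0,\ldots,y_n$ are Borel, by Lemma~\ref{norm_L}(d).

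\vspace*{2mm}\noindent
{\it Claim. }There are $n$, points $y_0,\ldots,y_{n-1}$ and nonempty open sets $V\subseteq Y_n$, $U\subseteq Y_{\geq n+1}$ such that, for comeager many $y\in V$, the section of $W_n$ at $(y_0,\ldots,y_{n-1},y)$ is comeager in $U$.

\vspace*{2mm}
Suppose not. We construct points $y_n\in Y_n$ and sets $G_n\subseteq Y_{\geq n}$, each a dense $G_\delta$ subset of a nonempty open set, so that $G_0\subseteq G$ and
\begin{equation}\label{fusion}
\{y_n\}\times G_{n+1}\subseteq G_n,\qquad \big(\{(y_0,\ldots,y_n)\}\times G_{n+1}\big)\cap W_n=\varnothing.
\end{equation}
Given $G_n$, write $G_n=\bigcap_jO_{n,j}$ with $O_{n,j}$ open. Choose an open box $V_n\times U_n$ around a point of $G_n$, so small that $G_n$ is comeager in it and
$$
\{(y_i,\ldots,y_{n-1})\}\times\overline{V_n\times U_n}\subseteq O_{i,j}\qquad (i,j\leq n).
$$
By our supposition and the Kuratowski--Ulam theorem, there is $y_n\in V_n$ for which the Borel set
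$$
\{z\in U_n\colon (y_n,z)\in G_n,\ (y_0,\ldots,y_n,z)\notin W_n\}
$$
is nonmeager. We choose $G_{n+1}$ inside it. Once the construction is finished, $(y_n,y_{n+1},\ldots)$ is a limit of points of $\{y_n\}\times G_{n+1}$, so it lies in $\overline{V_n\times U_n}$ for every $n$. Hence $(y_i,y_{i+1},\ldots)\in G_i$ for every $i$. By \eqref{fusion}, $(y_0,y_1,\ldots)$ belongs to $G$ and to no $W_n$, a contradiction.

\vspace*{2mm}
With the data from the claim, put $g(y,z)=g_n(y_0,\ldots,y_{n-1},y,z)$. The Borel set of triples $(y,z,z')$ with $\n{\pi g(y,z)-\pi g(y,z')}\leq 2\e$ is comeager in $V\times U\times U$. Fix $z\in U$ at which its section is comeager. For comeager many $y\in V$ we can then find $z'$ satisfying this inequality together with $\n{\pi g(y,z')-\p(y)}\leq\e$. Thus $g(\cdot,z)$ is a generic $3\e$-lift on $X_n$.
\end{proof}

The summation map $\F_X\to M_1$ is weakly continuous, so a Borel homomorphism has generic $\e$-lifts for all $\e>0$. We have therefore proved the following.

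\begin{theorem}\label{tame_T}
Every Borel homomorphism $M\to\QQ(N)$ is tame. Under OCA, every homomorphism $M\to\QQ(N)$ is tame.
\end{theorem}

\section{Lifting properly infinite algebras}
\subsection{Approximate splittings}
In this section $M$ is properly infinite and $\p\colon M\to\QQ(N)$ is a homomorphism with $\p(1)\neq 1$.

\begin{definition}
An {\it $\e$-splitting} of $\p$ is a map $\Lambda\colon M_1\to N_1$ such that $\pi\Lambda=\p$ on $M_1$ and the elements
\begin{equation}\label{defects}
\Lambda(x)^\ast\Lambda(y)-\Lambda(x^\ast y),\qquad \Lambda(x)+\Lambda(y)-\Lambda(x+y),\qquad \lambda\Lambda(x)-\Lambda(\lambda x)
\end{equation}
have $\nn{\cdot}$-norm at most $\e$ whenever they are defined and $|\lambda|\leq 1$.
\end{definition}
Note that then $\Lambda(x)^\ast\approx\Lambda(x)^\ast\Lambda(1)\approx\Lambda(x^\ast)$.

\begin{proposition}\label{existence_P}
If $\p$ is tame, then it has an $\e$-splitting for every $\e>0$.
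\end{proposition}
\begin{proof}
Choose isometries $s_{k,j}\in M$ ($k,j\geq 0$) with pairwise orthogonal ranges, and put
$$
\theta_k(x)=\sum_js_{k,j}xs_{k,j}^\ast,\qquad p_k=\theta_k(1),\qquad e^k_{ij}=s_{k,i}s_{k,j}^\ast.
$$
The matrix units $e^k_{ij}$ commute with the range of the homomorphism $\theta_k$. Let $F_k$ consist of $0$, $p_k$ and all finite sums of elements $\pm e^k_{ij}$ in which no row or column is used twice. For this block system take $X$ and $L_k$ as in Definition~\ref{tame_D}. We shall construct an $o(1)$-splitting.

\vspace*{2mm}\noindent
{\it Claim 1. }There is $k\in X$ such that for every $x\in M_1$ some $T_x\in N_1$ satisfies
$$
\p(p_k)\pi(T_x)=\pi(T_x)\p(p_k)=\p(\theta_k(x)),\qquad \nn{[T_x,L_k(a)]}\leq\e\quad (a\in F_k).
$$

Indeed, if each $k\in X$ had a counterexample $x_k$, then (T3) would fail for $z=\sum_k\theta_k(x_k)$.

\vspace*{2mm}
Fix this $k$, and write $L=L_k$, $e_{ij}=e^k_{ij}$ and $V_j=L(e_{j0})$.

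\vspace*{2mm}\noindent
{\it Claim 2. }For every $K\in\KK(N)$ with $\n{K}\leq 3$ there is $j$ with $L(e_{jj})K\approx 0$.

\vspace*{2mm}
We may assume that $\n{K}_2<\infty$. For $h\in\{-1,1\}^n$ put $d_h=\sum_{j=1}^nh_je_{jj}$, and let $D_j=2^{-n}\sum_hh_jL(d_h)$. By (T2) we have $L(d_h)\approx L(d_h-h_je_{jj})+h_jL(e_{jj})$, where the first summand does not depend on $h_j$. Thus $D_j\approx L(e_{jj})$, with an error independent of $n$. Bessel's inequality gives $\sum_{j=1}^n\n{D_jK}_2^2\leq\n{K}_2^2$. Hence, for large $n$, some $j$ satisfies $\nn{D_jK}\leq\e$, and the claim follows.

\vspace*{2mm}
Define $\Lambda(x)=V_0^\ast T_xV_0$. Since $V_j^\ast V_j\approx V_0^\ast V_0\approx V_0$, Claim~1 gives, for {\it every} $j$,
$$
V_j^\ast T_xV_j\approx V_0T_x\approx\Lambda(x),\qquad V_j^\ast T_x^\ast T_yV_j\approx T_x^\ast V_0^\ast V_0T_y\approx\Lambda(x)^\ast\Lambda(y).
$$
Therefore each element in \eqref{defects} is $\approx V_j^\ast SV_j$ for every $j$, where $S$ is respectively
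$$
T_x^\ast T_y-T_{x^\ast y},\qquad T_x+T_y-T_{x+y},\qquad \lambda T_x-T_{\lambda x}.
$$
In each case $\p(p_k)\pi(S)=0$, so $K=L(p_k)S\in\KK(N)$. By (T2) we have $V_j^\ast S\approx V_j^\ast L(e_{jj})K$, and by Claim~2 this is $\approx 0$ for some $j$.

Thus $\Lambda$ is an $o(1)$-splitting of $x\mapsto\p(sxs^\ast)$, where $s=s_{k,0}$. Lift $\p(s)$ to a partial isometry. Since $\p(1)\neq 1$, its initial and final projections have infinite complements, so it extends to a unitary $W\in N$. Then $W^\ast\Lambda(\cdot)W$ is an $o(1)$-splitting of $\p$.
\end{proof}

\subsection{Lifting to a representation}
To pass to the limit, we need to know that approximate splittings are almost unique up to conjugation.

\begin{lemma}[{\bf `Matching lemma'}]\label{matching_L}
If $\Lambda$ and $\Lambda'$ are $\e$-splittings of $\p$, then there is a unitary $W\in N$ with $\pi(W)\p(1)=\p(1)$ such that $W^\ast\Lambda'(x)W\approx\Lambda(x)$ for all $x\in M_1$.
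\end{lemma}
\begin{proof}
Choose isometries $s_k\in M$ with orthogonal ranges $e_k=s_ks_k^\ast$, indexed by the nodes of the binary tree. Put $D=\Lambda-\Lambda'$, which takes values in $\KK(N)$. For each $k$ pick a contraction $y_k\in e_kMe_k$ at which $\nn{D}$ is within $\e$ of its supremum over $(e_kMe_k)_1$. For a branch $t$, let $e_t$ and $y_t$ be the sums of $e_k$ and of $y_k$ over all nodes $k$ such that $t$ passes through the successor $k1$.

By Lemma~\ref{norm_L}(c), the space of branches is a countable union of sets on which $D(e_t)$ and $D(y_t)$ vary by at most $\e$. One of these sets is dense among the branches through some node $k$. Choose in it branches $t_1,t_2,t_3,t_4$ passing through $k10$, $k11$, $k00$, $k01$, respectively. The contractions $e_{t_1}-e_{t_3}$ and $y_{t_2}-y_{t_4}$ satisfy
$$
D(e_{t_1}-e_{t_3})\approx 0,\qquad D(y_{t_2}-y_{t_4})\approx 0.
$$
The three products $e_{t_1}y_{t_4}$, $e_{t_3}y_{t_2}$, $e_{t_3}y_{t_4}$ are equal, and $e_{t_1}y_{t_2}$ differs from them by the summand $y_k$. Hence $(e_{t_1}-e_{t_3})(y_{t_2}-y_{t_4})=y_k$, and so $D(y_k)\approx 0$. By the choice of $y_k$, we have $\Lambda\approx\Lambda'$ on the whole of $(e_kMe_k)_1$.

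Put $U=\Lambda'(s_k)^\ast\Lambda(s_k)$. Then $\pi U=\p(1)$ and
$$
U^\ast\Lambda'(x)U\approx\Lambda(s_k)^\ast\Lambda'(s_kxs_k^\ast)\Lambda(s_k)\approx\Lambda(x)\qquad (x\in M_1).
$$
In the same way $U^\ast U\approx\Lambda(1)$ and $UU^\ast\approx\Lambda'(1)$. Let $U=V|U|$ be the polar decomposition, and let $P$ be the spectral projection of $|U|$ for $[\frac12,1]$. We have $(|U|-P)^2\leq 2(|U|^2-|U|^4)$, so $U\approx VP$ and $\pi P=\pi(VP)=\p(1)$. As $\p(1)\neq 1$, the partial isometry $VP$ extends to a unitary $W$, and $\pi(W)\p(1)=\p(1)$. Finally, $WPW^\ast\approx\Lambda'(1)$, whence
$$
W^\ast\Lambda'(x)W\approx PW^\ast\Lambda'(x)WP\approx U^\ast\Lambda'(x)U\approx\Lambda(x).
$$
This completes the proof.
\end{proof}

\begin{theorem}\label{infinite_T}
If $M$ is properly infinite and $\p\colon M\to\QQ(N)$ is tame, with $\p(1)\neq 1$, then $\p=\pi\sigma$ for a normal homomorphism $\sigma\colon M\to N$.
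\end{theorem}
\begin{proof}
Choose $\e_n\downarrow 0$ so that the error in Lemma~\ref{matching_L} for $\e=\e_n$ is at most $2^{-n}$, and choose $\e_n$-splittings $\Lambda_n$ by Proposition~\ref{existence_P}. Conjugation by a unitary as in Lemma~\ref{matching_L} takes an $\e_{n+1}$-splitting of $\p$ to another one. Hence we can arrange, inductively, that $\nn{\Lambda_{n+1}(x)-\Lambda_n(x)}\leq 2^{-n}$ for all $x\in M_1$. By Lemma~\ref{norm_L}, the limit $\sigma(x)=\lim_n\Lambda_n(x)$ exists, it lifts $\p(x)$, and all the expressions \eqref{defects} vanish for $\sigma$. Thus $\sigma$ extends to a homomorphism $M\to N$, which is normal by Theorem~\ref{FF_T}.
\end{proof}

\section{Lifting finite algebras}
\noindent
In this section $N=\BB(\Hh)$, so that $\approx$ refers to the operator norm. We use the same symbol for the norm of $\QQ(\Hh)$. We continue to assume that $\p(1)\neq 1$.

\subsection{The measure algebra}
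Let $A=L^\infty[0,1]$, with $\tau$ the Lebesgue integral. The first lemma is a quantitative form of an argument of Johnson and Parrott \cite{JP}.

\begin{lemma}\label{closed_L}
If $\p\colon A\to\QQ(\Hh)$ is a limit of trivial homomorphisms, uniformly on $A_1$, then $\p$ is trivial.
\end{lemma}
\begin{proof}
First let $\sigma,\sigma'\colon A\to\BB(\Hh)$ be normal homomorphisms with $\n{\pi\sigma-\pi\sigma'}\leq\eta$, where $\eta>0$. Let $W$ be the weak average of $R(u)=\sigma'(u)\sigma(u^\ast)$ with respect to an invariant mean on the unitary group of $A$. Then $W=\sigma'(1)W\sigma(1)$ and $W\sigma(\cdot)=\sigma'(\cdot)W$. We claim that
\begin{equation}\label{W_est}
\n{\pi W-\pi\sigma(1)}\leq 4\eta.
\end{equation}

Call a projection $p$ {\it bad} if $\n{\sigma'(p)(R(u)-R(1))\sigma(p)}>3\eta$ for some unitary $u$. This condition is open for convergence in measure. If there were bad projections of arbitrarily small measure, we could take a sequence of them with rapidly decreasing measures and remove from each one all the later ones. This would give pairwise orthogonal bad projections $p_k$, with witnesses $u_k$. A unitary $u$ with $up_k=u_kp_k$ for all $k$ would then satisfy $\n{\pi(R(u)-R(1))}\geq 3\eta$. This is impossible, as each $\pi R(u)$ is within $\eta$ of $\pi\sigma(1)$.

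Hence there is a finite partition of unity into projections $p_j$ which are not bad. Since $W=\sum_j\sigma'(p_j)W\sigma(p_j)$, the operator $W$ is within $3\eta$ of $\sum_j\sigma'(p_j)\sigma(p_j)$. The last sum is the average of the finitely many operators $R(\sum_j\pm p_j)$, which proves \eqref{W_est}.

Now choose normal $\sigma_n$ with $\n{\pi\sigma_n-\p}\leq 2^{-n}\e$, and intertwiners $W_n$ from $\sigma_n$ to $\sigma_{n+1}$ as above. By \eqref{W_est}, the products $\pi(W_n\cdots W_1)$ converge to some $w=\p(1)\,w\,\pi\sigma_1(1)$ with $w\,\pi\sigma_1(\cdot)=\p(\cdot)\,w$ and $w\approx\pi\sigma_1(1)\approx\p(1)$. For small $\e$, the elements $w^\ast w$ and $ww^\ast$ are invertible in the corners given by $\pi\sigma_1(1)$ and $\p(1)$. The polar part of $w$ then conjugates $\pi\sigma_1$ to $\p$, and Lemma~\ref{trivial_L} applies.
\end{proof}

We shall use Kazhdan's theorem \cite{kazhdan}: a map $U$ from an abelian group into a unitary group with $\sup_{g,h}\n{U(gh)-U(g)U(h)}\leq\e$ is uniformly within $o(1)$ of a unitary representation. It has the following consequence.
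\begin{itemize}[leftmargin=28pt]
\item[(K)] Let $B$ be a Boolean algebra and let $L\colon B\to\BB(\Hh)$ be bounded by $2$. Suppose that $L(a)^\ast L(b)\approx L(ab)$ for all $a,b$, and $L(a)+L(b)\approx L(a+b)$ for disjoint $a,b$. Then $L\approx\rho$ for a multiplicative, finitely additive, projection-valued map $\rho$.
\end{itemize}
Indeed, we may assume that each $L(a)$ is a projection. Applying Kazhdan's theorem to $1-2L$ and the operation of symmetric difference, we get a representation $1-2\rho$. The projections $\rho(a)\rho(b)$ and $\rho(ab)$ commute and, for small $\e$, are at distance less than one. Hence they are equal.

\begin{lemma}\label{local_L}
Let $\p\colon A\to\QQ(\Hh)$ be tame and $\delta>0$. Every nonzero projection of $A$ has a nonzero subprojection $q$ such that $\n{\pi\sigma-\p|_{Aq}}\leq\delta$ for some normal homomorphism $\sigma\colon Aq\to\BB(\Hh)$.
\end{lemma}
\begin{proof}
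Choose nonzero orthogonal subprojections $p_k$ of the given projection. Identify $Ap_k$ with $L^\infty$ of the Cantor set, and let $F_k$ be the algebra of clopen sets. Take $X$ and $L_k$ as in Definition~\ref{tame_D}. By (K), there are spectral measures $E_k$ on the Cantor set, of total mass $P_k\leq 1$, with $L_k\approx E_k$ on $F_k$. Each $E_k$ has countably many atoms, so, as in \cite{DH}, we can choose a closed set $C_k$ of positive measure which avoids them. Let
$$
\mathcal{D}_k=\{T\in\BB(\Hh)\colon T=TE_k(C_k),\ T\mbox{ commutes with }E_k\}.
$$
This algebra contains no nonzero finite rank projection, so $\pi$ is isometric on it.

Consider any projections $e_k\leq\mathbf{1}_{C_k}$ in $Ap_k$, and a contraction $T$ lifting $\p(\sum_ke_k)$. Let $k\in X$ be large. By (T3), $[T,E_k(a)]\approx 0$ for all clopen $a$. Averaging over the group of all $1-2E_k(a)$, we obtain $T'\approx T$ commuting with $E_k$. Also, $TE_k(a)\approx 0$ for all clopen $a$ disjoint from $C_k$, so $T(P_k-E_k(C_k))\approx 0$. Thus
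$$
\p(e_k)\approx\pi(TP_k)\approx\pi(T'E_k(C_k))\in\pi(\mathcal{D}_k).
$$
Since the sequence $(e_k)$ was arbitrary, there is a single $k$ such that {\it every} projection $e\leq c:=\mathbf{1}_{C_k}$ has some $L(e)\in\mathcal{D}_k$ with $\pi L(e)\approx\p(e)$. As $\pi$ is isometric on $\mathcal{D}_k$, the map $L$ satisfies the assumptions of (K). The resulting map $\rho$ extends to a homomorphism $\sigma\colon Ac\to\BB(\Hh)$ with $\n{\pi\sigma-\p|_{Ac}}\leq o(1)$, which is at most $\delta$ for small $\e$.

Finally, let $\nu(e)=\sum_i2^{-i}\n{\sigma(e)\xi_i}^2$ for an orthonormal basis $(\xi_i)$, and fix $m>\nu(c)/\tau(c)$. A maximal orthogonal family of projections $e\leq c$ with $\nu(e)>m\tau(e)$ cannot have sum $c$. Let $q\neq 0$ be the complement of its sum in $c$. Then $\nu\leq m\tau$ below $q$, so $\sigma$ is normal on $Aq$.
\end{proof}

\begin{theorem}\label{abelian_T}
If $\p\colon A\to\QQ(\Hh)$ is tame and $\delta>0$, then $\p$ is trivial on $Aq$ for some projection $q$ with $\tau(1-q)<\delta$.
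\end{theorem}
\begin{proof}
Call $q$ {\it $n$-good} if $\p|_{Aq}$ is within $1/n$ of a trivial homomorphism which sends $q$ to $\p(q)$. Close projections are conjugate by a unitary close to $1$, so by Lemma~\ref{local_L} every nonzero projection dominates a nonzero $n$-good one. Finite orthogonal sums of $n$-good projections are $n$-good, because the errors lie in orthogonal corners. Hence there are $n$-good $q_n$ with $\tau(1-q_n)<2^{-n}\delta$ for $n\geq 1$. Apply Lemma~\ref{closed_L} on $q=\bigwedge_nq_n$.
\end{proof}

One cannot always take $q=1$: if $\chi$ is a character of $A$ and $e\neq 0$ is a projection of $\QQ(\Hh)$, then $a\mapsto\chi(a)e$ is not trivial.

\subsection{Central sequences}
Let $M$ be a II$_1$ factor with trace $\tau$, and let $\n{\cdot}_2$ now refer to $\tau$. Property $\Gamma$ passes to corners, and it implies that every finite set almost commutes in $\n{\cdot}_2$ with a self-adjoint unitary of trace zero \cite{dixmier}. We need the following consequence of Christensen's similarity theorem \cite{christensen}: there is an absolute constant $\kappa$ such that every unital multiplicative linear map of norm at most $2$, from a factor with property $\Gamma$ into the operators on a Hilbert space, has completely bounded norm at most $\kappa$. If $\alpha,\beta$ are unital representations of such a factor and $\Delta(a)=\alpha(a)Y-Y\beta(a)$, we obtain
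\begin{equation}\label{cb}
\n{\Delta}_{\mathrm{cb}}\leq\kappa\n{\Delta}
\end{equation}
by applying this to the triangular matrix with diagonal $\alpha,\beta$ and corner $\Delta/\n{\Delta}$.

\begin{theorem}\label{gamma_T}
If $M$ is a {\rm II}$_1$ factor with property $\Gamma$, then every tame homomorphism $\p\colon M\to\QQ(\Hh)$ with $\p(1)\neq 1$ is trivial.
\end{theorem}
\begin{proof}
We may assume that $\p\neq 0$.

\vspace*{2mm}\noindent
\underline{\it Part 1.} Choose commuting unital copies of $\MM_2$ in $M$, and self-adjoint unitaries $u_n$ of trace zero in the $n$th copy, so that $\n{[u_n,a]}_2\to 0$ for all $a\in M$. This is done by induction. If $B_m\cong\MM_{2^m}$ is generated by the first $m$ copies, then $M=B_m\otimes(B_m'\cap M)$, and we apply property $\Gamma$ of the second factor to the matrix entries of the first $m$ terms of a $\n{\cdot}_2$-dense sequence.

The $u_n$ generate an algebra $A\cong L^\infty[0,1]$, which is the diagonal of the hyperfinite factor generated by all the $B_m$. By Theorem~\ref{abelian_T}, $\p$ is trivial on $Aq$ for some $q$ of trace $\frac12$. Projections of equal trace in this diagonal are conjugate by a unitary normalizing it \cite{dye}. Hence $\p$ is trivial on $A(1-q)$ too, and so $\p|_A=\pi\sigma$ with $\sigma$ normal. Replacing $\Hh$ by $\sigma(1)\Hh$, we assume from now on that $\p$ and $\sigma$ are unital.

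Put $U_n=\sigma(u_n)$. For $a\in M$ let $\psi(a)$ be the weak limit of $U_nTU_n$ along a fixed nonprincipal ultrafilter, where $T$ lifts $\p(a)$. Since $U_n\to 0$ weakly, this does not depend on $T$, and $\psi$ is a unital completely positive map extending $\sigma$. If $b\in B_m$, then by Theorem~\ref{JP_T} some lift of $\p(b)$ commutes with all $U_n$, $n>m$. Consequently,
\begin{equation}\label{module}
\pi\psi(b)=\p(b),\qquad \psi(bab')=\psi(b)\psi(a)\psi(b')\qquad (b,b'\in B_m,\ a\in M).
\end{equation}

\noindent
\underline{\it Part 2.} Let $p_k=2^{-k}(1-u_k)\prod_{n<k}(1+u_n)$ and $P_k=\sigma(p_k)$ for $k\geq 1$. Then $p_k$ is a minimal projection of $B_k$ and $\sum_kp_k=1$. Given contractions $a_k\in p_kMp_k$, Theorem~\ref{JP_T} provides a lift of $\p(\sum_ka_k)$ of the form $T=\sum_kT_k$, where $T_k=P_kT_kP_k$.

\vspace*{2mm}\noindent
{\it Claim. }For every such lift, $\n{T_k-\psi(a_k)}\to 0$.

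\vspace*{2mm}
It suffices to test this on arbitrary unit vectors $\xi_k\in P_k\Hh$. For each $k$ choose indices $n=n(k,j)$ such that $U_nT_kU_n\to\psi(a_k)$ weakly as $j\to\infty$, and such that $c_{k,j}=u_na_ku_n-a_k$ satisfies $\n{c_{k,j}}_2\leq 4^{-j}$. By Chebyshev's inequality, the projections
$$
q_{k,j}=\bigvee_{i\geq j}\mathbf{1}_{(2^{-i},\infty)}(|c_{k,i}|)\leq p_k
$$
decrease to $0$ as $j\to\infty$, and $\n{c_{k,j}(1-q_{k,j})}\leq 2^{-j}$.

Since $Ap_k$ is diffuse, there is a unitary $w\in M$ commuting with all $p_k$ such that every $w^\ast q_{k,j}w$ lies in $A$. Applying Theorem~\ref{JP_T} to a logarithm of $w$, we lift $\p(w)$ to a unitary $W$ commuting with all $P_k$. Then $\sigma'(d)=W\sigma(w^\ast dw)W^\ast$ is a normal lift of $\p$ on $wAw^\ast$, and $\sigma'(p_k)=P_k$. Choose $j(k)\geq k$ so large that, with $n_k=n(k,j(k))$,
\begin{equation}\label{choice}
\n{\sigma'(q_{k,j(k)})\xi_k}\leq\tfrac1k,\qquad \n{(\psi(a_k)-T_k)\xi_k}\leq\n{(U_{n_k}T_kU_{n_k}-T_k)\xi_k}+\tfrac1k.
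\end{equation}
Put $u=\sum_ku_{n_k}p_k$ and $q=\sum_kq_{k,j(k)}$. The operator $S=(\sigma(u)T\sigma(u)-T)(1-\sigma'(q))$ lifts the image under $\p$ of $\sum_kc_{k,j(k)}(1-q_{k,j(k)})$. Hence $S\sum_{k\geq m}P_k$ has essential norm at most $2^{-m}$, and so $S\xi_k\to 0$. Together with \eqref{choice}, this proves the claim.

\vspace*{2mm}\noindent
\underline{\it Part 3.} Apply the claim to $T$ and to $T^\ast T$. Since $(a_k)$ was arbitrary, the numbers
$$
\e_k=\sup\big\{\n{\pi\psi(a)-\p(a)}+\n{\psi(a^\ast a)-\psi(a)^\ast\psi(a)}\colon a\in(p_kMp_k)_1\big\}
$$
tend to zero. Let $\psi=V^\ast\alpha(\cdot)V$ be a Stinespring dilation, and let $\Delta(a)=[\alpha(a),VV^\ast]$. The restriction of $\Delta$ to $p_kMp_k$ has norm at most $\sqrt{\e_k}$. By \eqref{module}, $\Delta$ vanishes on $B_k$, so it is the $2^k\times 2^k$ amplification of that restriction. Now \eqref{cb} gives $\n{\Delta}\leq\kappa\sqrt{\e_k}$ for all $k$. Thus $\Delta=0$ and $\psi$ is a homomorphism. The same argument applies to $\Delta=\pi\psi-\p$, in a faithful representation of $\QQ(\Hh)$, and gives $\n{\pi\psi-\p}\leq\kappa\e_k\to 0$.

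Finally, every orthogonal sequence of projections in $M$ is unitarily conjugate to one in $A$, where $\psi=\sigma$. Hence $\psi$ is completely additive, that is, normal.
\end{proof}

\section{Applications}
\noindent
We can now prove the assertions announced in the introduction.

\begin{theorem}\label{main_T}
Let $\p\colon M\to\QQ(N)$ be a homomorphism, and assume that $\p$ is Borel or that OCA holds.
\begin{enumerate}[label={\rm (\roman*)}, leftmargin=26pt]
\item If $M$ is properly infinite, then $\p$ is trivial.
\item If $M$ is a {\rm II}$_1$ factor with property $\Gamma$ and $N=\BB(\Hh)$, then $\p$ is trivial.
\item If $M=L^\infty[0,1]$ and $N=\BB(\Hh)$, then $\p$ is trivial on $Mq$ for projections $q$ of measure arbitrarily close to one.
\end{enumerate}
\end{theorem}
\begin{proof}
Conjugation by a nonunitary isometry of $\QQ(N)$ preserves the hypothesis and, by Lemma~\ref{trivial_L}, does not affect the conclusions. So we may assume that $\p(1)\neq 1$. By Theorem~\ref{tame_T}, $\p$ is tame, and we apply Theorems~\ref{infinite_T}, \ref{gamma_T} and \ref{abelian_T}.
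\end{proof}

As in the BDF theory, a {\it unital extension} of $M$ by $\KK(\Hh)$ is given by its Busby invariant, a unital embedding $M\to\QQ(\Hh)$. Two extensions are {\it equivalent} if these embeddings are conjugate by $\pi(U)$ for a unitary $U\in\BB(\Hh)$.

\begin{corollary}\label{BDF_C}
Let $M$ be an infinite factor, or a {\rm II}$_1$ factor with property $\Gamma$. Every Borel unital extension of $M$, and under OCA every unital extension of $M$, has the form \eqref{trivial} with $\sigma$ unital. The unitary equivalence class of $\sigma$ and the Fredholm index of $v$ form a complete invariant of the extension. The equivalence classes are thus parametrized by $\Z$ in types {\rm I}$_\infty$ and {\rm III}, and by $(0,\infty]\times\Z$ in type {\rm II}.
\end{corollary}
\begin{proof}
The first assertion follows from Theorem~\ref{main_T} and Lemma~\ref{trivial_L}. Suppose that the extensions given by $(\sigma_1,v_1)$ and $(\sigma_2,v_2)$ are equivalent. Then $v_2^\ast\pi(U)v_1$ intertwines $\pi\sigma_1$ and $\pi\sigma_2$, for some unitary $U$. By Theorem~\ref{JP_T}, applied to the range of $\sigma_1\oplus\sigma_2$, this element lifts to an intertwiner $W$. The operators $1-W^\ast W$ and $1-WW^\ast$ are compact and commute with $\sigma_1$ and $\sigma_2$, respectively. As $M$ has no finite-dimensional representations, they vanish. Hence $\sigma_1$ and $\sigma_2$ are equivalent, and $v_1$, $v_2$ have the same index. The converse holds because unitaries of index zero lift to unitaries.

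It remains to list the classes of $\sigma$. In type III there is only one. In type I$_\infty$, injectivity of $\pi\sigma$ forces infinite multiplicity. In type II they are classified by the Murray--von Neumann dimension, and $\pi\sigma$ is always injective.
\end{proof}

\begin{corollary}\label{breuer_C}
Assume OCA, and let $N$, $\widetilde N$ be factors of type {\rm I}$_\infty$ or {\rm II}$_\infty$. Every isomorphism $\Phi\colon\QQ(N)\to\QQ(\widetilde N)$ is, up to an inner automorphism, induced by an isomorphism $N\to\widetilde N$. The natural map $\mathrm{Out}(N)\to\mathrm{Out}(\QQ(N))$ is a group isomorphism.
\end{corollary}
\begin{proof}
By Theorem~\ref{main_T}(i), $\Phi\pi=v\,\pi\sigma(\cdot)\,v^\ast$ with $\sigma\colon N\to\widetilde N$ unital and normal, hence injective. Since $\Phi$ is onto, $\widetilde N=\sigma(N)+\KK(\widetilde N)$. Choose isometries $S_j\in\sigma(N)$ with orthogonal ranges. For $y\in\widetilde N$ write $\sum_jS_jyS_j^\ast=\sigma(x)+K$ with $K\in\KK(\widetilde N)$. Then $y=S_j^\ast\sigma(x)S_j+S_j^\ast KS_j$, and the last term tends weakly to zero by Lemma~\ref{norm_L}. As $\sigma(N)$ is weakly closed, $y\in\sigma(N)$.

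It remains to show that an automorphism $\sigma$ of $N$ is inner whenever it induces conjugation by a unitary $v\in\QQ(N)$. Apply Theorem~\ref{JP_T} to $\{x\oplus\sigma(x)\colon x\in N\}\subset\MM_2(N)$. It gives a lift $W$ of $v$ with $Wx=\sigma(x)W$ for all $x\in N$. The elements $W^\ast W$ and $WW^\ast$ are central and lift $1$, so $W$ is unitary.
\end{proof}

We next return to the two lifting problems discussed in \cite{K}.

\begin{corollary}\label{semigroup_C}
Assume OCA. Let $M$ be a unital \cs-subalgebra of $\QQ(\Hh)$ which is isomorphic to a properly infinite von Neumann algebra, or to a {\rm II}$_1$ factor with property $\Gamma$. Then there is a unitary $v\in\QQ(\Hh)$ such that:
\begin{enumerate}[label={\rm (\alph*)}, leftmargin=24pt]
\item for every abelian \cs-subalgebra $D\subseteq M$, the algebra $v^\ast Dv$ has an abelian lift;
\item for every weak$^\ast$ continuous semigroup $(q(t))_{t\geq 0}$ in $M$ with $q(0)=1$, there is a $C_0$-semigroup $(T(t))_{t\geq 0}$ on $\Hh$ with $\pi T(t)=v^\ast q(t)v$ for all $t\geq 0$. If $q(t)$ is normal, then so is $T(t)$.
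\end{enumerate}
\end{corollary}
\begin{proof}
Write the inclusion in the form \eqref{trivial}, with $\sigma$ unital, and take $\sigma(D)$ and $T(t)=\sigma(q(t))$. This semigroup is weakly continuous because $\sigma$ is normal, and weakly continuous semigroups are strongly continuous.
\end{proof}

Our last observation shows that the classification of {\it all} unital extensions in Corollary~\ref{BDF_C} is independent of ZFC.

\begin{proposition}\label{CH_P}
Under CH, every infinite-dimensional factor $M$ has a unital embedding into $\QQ(\Hh)$ which is not trivial.
\end{proposition}
\begin{proof}
Let $C$ be the unitization of $c_0(\omega_1)$. Under CH the algebra $M\otimes C$ has density $\aleph_1$, so it embeds into $\QQ(\Hh)$ by \cite{FHV}. Passing to a corner, we can make the embedding unital. The commutant of the image of $M$ then contains uncountably many pairwise orthogonal nonzero projections. For a trivial unital embedding, however, Theorem~\ref{JP_T} shows that this commutant is isomorphic to $\pi(\sigma(M)')\cong\sigma(M)'$, which acts faithfully on a separable Hilbert space.
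\end{proof}

\end{document}
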